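\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\title[Whittaker--Fourier coefficients over function fields]
{Whittaker--Fourier coefficients of cusp forms of Steinberg type over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\bs}{\backslash}
\newcommand{\dG}{\widehat{G}}
\newcommand{\dg}{\widehat{\mathfrak{g}}}
\newcommand{\whit}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
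\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove the Lapid--Mao formula for split simple adjoint groups over function fields of large characteristic, for cusp forms which are Steinberg at their ramified places and have Zariski dense Langlands parameter. The argument is uniform in the group and covers $F_4$, $E_6$, $E_7$ and $E_8$.
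\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lapid and Mao \cite{LM1}, sharpening a conjecture of Sakellaridis--Venkatesh \cite{SV}, predicted the exact size of the Whittaker--Fourier coefficient of a cusp form on any quasi-split group. The known proofs are tied to particular groups. In this paper we prove the prediction for a class of ramified forms over function fields, by a method which does not depend on the Dynkin type.

Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $k=\FF_q$, with function field $F$ and ring of adeles $\A$. Let $G$ be a split semisimple group with Borel subgroup $B=TN$, and let $\psi_N$ be a non-degenerate character of $N(F)\bs N(\A)$. Using probability measures, put
\[
\whit(\varphi)=\int_{N(F)\bs N(\A)}\varphi(u)\psi_N(u)^{-1}\,du,\qquad
(\varphi,\varphi')=\int_{G(F)\bs G(\A)}\varphi\overline{\varphi'}.
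\]
The \emph{generic spectrum} is the orthogonal complement, among cusp forms, of the largest subrepresentation on which $\whit$ vanishes. It is multiplicity free. Set $\Delta_v=\prod_i\zeta_v(m_i+1)$, where the $m_i$ are the exponents of $G$, and $\Delta^\Sigma=\prod_{v\notin\Sigma}\Delta_v$. V.~Lafforgue \cite{VL} attaches to cusp forms parameters $\sigma$ with values in the dual group $\dG$. Let $\cS_\sigma$ be the centralizer of $\sigma$ modulo the center $Z$ of $\dG$. The conjecture is stated in \cite{LM1} for number fields. For function fields it reads as follows.

\begin{conjecture}[{\cite[Conjecture 1.1]{LM1}}]
Let $\pi$ be an irreducible constituent of the generic spectrum, with parameter $\sigma$. For $\varphi\in\pi$ and every large finite set of places $\Sigma$,
\begin{equation}\label{eq: LM}
|\whit(\varphi)|^2=\frac1{|\cS_\sigma|}\,\frac{\Delta^\Sigma}{L^\Sigma(1,\sigma,\Ad)}
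\int^{st}_{N(F_\Sigma)}(\pi(u)\varphi,\varphi)\,\psi_N(u)^{-1}\,du.
\end{equation}
\end{conjecture}

Here $\int^{st}$ is the integral over any sufficiently large compact open subgroup, and the $\Sigma$-integral points of $N$ have covolume one.

For type $A$ the formula comes from Rankin--Selberg theory \cite[\S4]{LM1}, and we leave this case aside. For each of the other root systems we exclude finitely many characteristics, as specified in \S\ref{sec: notation}.

\begin{theorem}\label{thm: main}
Let $G$ be split, simple, adjoint and not of type $A$. Let $\pi$ be a cuspidal representation of $G(\A)$ which is an unramified twist of the Steinberg representation at the places of a non-empty set $S$, and is unramified elsewhere. Assume that its parameter $\sigma$ has Zariski dense image. Then $\pi$ occurs in the generic spectrum, and there it satisfies \eqref{eq: LM}, with $\cS_\sigma=1$.
\end{theorem}

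There is no further condition on $q$, $g$ or $S$. The image of $\sigma$ always contains a regular unipotent element (Lemma \ref{lem: tempered}). For $G_2$, $F_4$, $E_7$ and $E_8$, Dynkin's classification therefore shows that the density assumption only excludes parameters whose connected monodromy group is a principal subgroup of type $A_1$. We do not treat non-dense parameters, other kinds of ramification, or number fields.

For a suitably placed Iwahori-fixed vector $\varphi$ the theorem says that
\[
\sum_{x\in\cB(k)}\frac{|\varphi(x)|^2}{|\Aut x|}=|Z|\,q^{\dim\cB+\dim\Bun_N}\,L(1,\sigma,\Ad)\,|\whit(\varphi)|^2.
\]
Here $\cB$ is the stack of $G$-bundles with Borel reductions at $S$, and $\Bun_N$ is the stack of $N$-bundles defined in \S\ref{sec: steinberg}.

For classical groups over number fields the main tool has been automorphic descent. Lapid and Mao used it for metaplectic groups \cite{LM3}, and in \cite{LM2} they reduced the case of unitary groups, under working assumptions, to a local identity. Unitary groups were then treated in \cite{BC,Mo}. Symplectic and even orthogonal groups are treated in \cite{LMM}, assuming archimedean temperedness. These proofs rely on the transfer to general linear groups, which is not available in the required form for $F_4$, $E_6$, $E_7$ or $E_8$. We know of no earlier result for ramified forms on these groups.

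For everywhere unramified forms over function fields, \eqref{eq: LM} is an expected consequence of the geometric Langlands correspondence; see \cite[\S7]{FN} and \cite{BSV}. We need this case only up to a power of $q$, and we derive it from the preprints \cite{GR,O1}. No ramified form of that correspondence is used. The closest geometric work is \cite{O2}, which constructs Hecke eigensheaves for dense parameters with regular unipotent monodromy at one point.

The proof has two parts. Let $c_n$ be the ratio of the two sides of \eqref{eq: LM} for the restriction of $\sigma$ to $F\FF_{q^n}$. In Part \ref{part: one} we show that
\[
c_n=\alpha_1^n+\dots+\alpha_m^n,\qquad |\alpha_j|=1.
\]
In Part \ref{part: two} we show that $c_n\equiv1\pmod\ell$ for arbitrarily large primes $\ell$ and sufficiently divisible $n$. The reason is that $\sigma$ becomes unramified modulo $\ell$ on a cyclic cover of degree $\ell$, and that passing to this cover does not change the ratio modulo $\ell$. Together the two statements force $m=1$.

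Several ideas are borrowed. The averaging operators of \S\ref{sec: projector} go back to Laumon and to \cite{FGV2}. The argument of Lemma \ref{lem: artin} is modelled on F{\ae}rgeman--Raskin \cite{FR}. Lemma \ref{lem: commutator} is a commutator relation of the kind used by Z.~Wang \cite{Wa} to produce adjoint $L$-functions in the unramified setting. Smith theory was brought to automorphic forms by Treumann--Venkatesh \cite{TV}, and applied to base change over function fields by Feng \cite{Fe}.

\section{Notation and preliminaries}\label{sec: notation}

From now on $G$ is as in Theorem \ref{thm: main}. It has rank $r\ge2$ and Coxeter number $h\ge4$. We assume that the characteristic $p$ of $k$ exceeds $2h$ and satisfies the conditions of \cite[\S14.4.1, \S D.1.1]{AGKRRV}, under which \cite{GR,O1} work. These hold for all but finitely many $p$.

Let $\rho$ and $\rho^\vee$ be the half sums of the positive roots and coroots of $G$. Let $V_1,\dots,V_r$ be the fundamental representations of $\dG$, and let $\dg$ be its Lie algebra. For each prime $\ell\ne p$ which occurs we identify $\Ql$ with $\mathbb C$.

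\subsection{Parameters}
A parameter is \emph{dense} if its image is Zariski dense. The image of the geometric fundamental group is then dense as well. We write $V_\sigma$ for the local system attached to $\sigma$ and a representation $V$. We use the following facts.
\begin{itemize}
\item A cuspidal representation of $G$, or up to twist of a Levi subgroup, has a semisimple parameter which matches its Satake parameters \cite{VL}. If $\pi_v$ is a subquotient of the principal series of a character $\chi$, the semisimplified local parameter is that of $\chi$ \cite{GL}.
\item Two homomorphisms to $\dG(\Ql)$ with the same traces on all $V_i$, one of which has dense image, are conjugate \cite[\S6]{BHKT}.
\item A dense parameter is pure of weight zero \cite{LL} and belongs to a compatible system of dense parameters. There is a number field such that, for all primes $\ell$ split in it outside a set of density zero, the members above $\ell$ have image conjugate to $\dG(\Z_\ell)$ \cite[\S6]{BHKT}.
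\item At a fixed level, the Hecke eigenvalues on the non-cuspidal part of $L^2$ lie in finitely many families $\sigma_Mz^{\deg}$, where $\widehat M$ is a proper Levi subgroup and $z\in Z(\widehat M)^\circ$. This follows from the first fact and \cite{MW}.
\end{itemize}

\begin{lemma}\label{lem: tempered}
Let $\pi$ be cuspidal, and an unramified twist of the Steinberg representation at $v$. Then its parameter $\sigma$ is pure of weight zero, and its monodromy at $v$ is regular unipotent.
\end{lemma}

\begin{proof}
The monodromy at $v$ is unipotent, and the Frobenius has semisimple part $q_v^{\rho}$ modulo $Z$. So the monodromy operator lies in the span of the simple root vectors, and is regular in a standard Levi subgroup $L$ of $\dG$. By \cite{LL} the irreducible constituents of each $V_\sigma$ are pure. Deligne's theorem on local monodromy \cite[1.8.4]{De} then shows that all Satake parameters of $\pi$ have real part $w=\rho-\rho_L$. We must prove that $L=\dG$.

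If $L$ is a torus then $w=\rho$, and $\pi$ is one-dimensional by the Howe--Moore theorem. Otherwise, if $L\ne\dG$, the set $J$ of simple roots $\alpha$ with $\langle\alpha,w\rangle>1$ is non-empty, since it contains those adjacent to $L$. Let $Q$ be the standard parabolic subgroup omitting $J$, and let $\mu$ be the sum of the fundamental coweights indexed by $J$.

At an unramified place $x$, let $\pi_M$ be the spherical representation of the Levi factor of $Q$ with the same dominant parameter as $\pi_x$. For $t\ge0$ let $I_t$ be induced from the twist of $\pi_M$ by $t\mu$. It is a quotient of a dominant principal series. It also embeds in an antidominant one, because the roots outside the Levi factor take values of modulus greater than $q_x$ on the parameter. Hence $I_t$ is irreducible, and $I_0=\pi_x$. A Weyl element which makes $\pi_x$ hermitian sends $w$ to $-w$, hence $\mu$ to $-\mu$. So all the $I_t$ are hermitian, and by continuity they are unitary. This is absurd for large $t$.
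\end{proof}

\subsection{The constant $c(\tau)$}\label{sec: constant}
Call a parameter $\tau$ \emph{admissible} if it is dense and its monodromy at each place is trivial or regular unipotent. Let $\cA_\tau$ be the sum of the cuspidal representations with parameter $\tau$ which have Iwahori-fixed vectors at all places.

Their local components are determined by $\tau$. Where $\tau$ is unramified we get a unitary unramified principal series, which is irreducible because $G$ is adjoint. Elsewhere we get, up to an unramified twist, an infinite-dimensional unitary constituent of $C^\infty(B\bs G)$. By Casselman's theorem this is the Steinberg representation \cite[Ch.~XI]{BW}.

So $\cA_\tau$ is isotypic, and meets the generic spectrum in at most one irreducible representation. By local uniqueness, the left side of \eqref{eq: LM} on this representation is a constant $c(\tau)>0$ times the right side. If there is no such representation we put $c(\tau)=0$. By Lemma \ref{lem: tempered}, Theorem \ref{thm: main} follows from the next statement.

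\begin{theorem}\label{thm: c}
If $\sigma$ is admissible and is ramified at some place, then $c(\sigma)=1$.
\end{theorem}

All non-degenerate characters are conjugate under $T(F)$. We may therefore define $\psi_N$ by the residues of a rational differential $\omega$, of order $d_v$ at $v$. Given a finite set $\Sigma$, define $K=\prod_vK_v$ by
\begin{equation}\label{eq: K}
K_v=\begin{cases}\Ad(\rho^\vee(\varpi_v^{-d_v}))\,G(\mathcal O_v),&v\notin\Sigma,\\
\Ad(\rho^\vee(\varpi_v^{-d_v-1}))\,I_v^-,&v\in\Sigma,\end{cases}
\end{equation}
where $I_v^-$ is the Iwahori subgroup of the opposite Borel subgroup $B^-$. Then $\psi_N$ is trivial on $N(\A)\cap K$. Put
\[
b=(g-1)\dim G+\deg\Sigma\cdot\dim N,\qquad q^{-\nu}=\vol(N(\A)\cap K).
\]

\begin{lemma}\label{lem: sum}
Let $\tau$ be admissible and unramified outside $\Sigma$. If $\varphi$ runs over an orthonormal basis of $\cA_\tau^K$ for the measure with $\vol K=1$, then
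\[
\sum_\varphi|\whit(\varphi)|^2=\frac{c(\tau)\,q^{-b-\nu}}{|Z|\,L^\Sigma(1,\tau,\Ad)\prod_{v\in\Sigma}\Delta_v}.
\]
\end{lemma}

\begin{proof}
We have to compute $J_v=\int^{st}\tr(e_{K_v}\pi_v(u)e_{K_v})\psi_N(u)^{-1}du$. For $v\notin\Sigma$ it equals $\vol(N\cap K_v)\Delta_v/L_v(1,\tau,\Ad)$ by \cite[\S2]{LM1}.

Let $v\in\Sigma$. The number $J_v$ is additive in $\pi_v$ and vanishes on non-generic representations. So we may replace $\pi_v$ by a full unramified principal series. Let $K_0\supset K_v$ be the conjugate of $G(\mathcal O_v)$ implicit in \eqref{eq: K}. On $N\cap K_0$ the character $\psi_N$ comes from a non-degenerate character of $N(k_v)$, with idempotent $e_\psi$. This idempotent sends a $K_v$-fixed vector to one supported on $Bw_0(N\cap K_0)$. Hence the stable integral is the integral over $N\cap K_0$, and
\[
J_v=\vol(N\cap K_0)\,\tr(e_{B^-}e_\psi\mid\mathbb C[B(k_v)\bs G(k_v)]).
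\]
The only irreducible representation of $G(k_v)$ on which both idempotents are non-zero is the Steinberg representation, of dimension $|N(k_v)|$. The trace on the regular representation is $|G(k_v)|/|B(k_v)||N(k_v)|$. Therefore
\[
J_v=\vol(N\cap K_v)\,[G(k_v):B(k_v)]\,q_v^{-\dim N}.
\]
Finally, the Tamagawa number of $G$ is $|Z|$. So the measure in \eqref{eq: LM} gives $K$ the volume $|Z|^{-1}q^{(1-g)\dim G}\prod_v\Delta_v^{-1}\prod_{v\in\Sigma}[G(k_v):B(k_v)]^{-1}$. Multiplying these factors gives the lemma.
\end{proof}

\part{Extension of the field of constants}\label{part: one}

In this part $\sigma$ is admissible, $S\ne\emptyset$ is its ramification set, $\Sigma=S$ and $U=X\setminus S$. Let $k_n=\FF_{q^n}$, and let $c_n$ be the constant attached to the restriction of $\sigma$ to $Fk_n$.

\begin{theorem}\label{thm: power sum}
There are complex numbers $\alpha_1,\dots,\alpha_m$ of modulus one, with $m\ge0$, such that $c_n=\sum_j\alpha_j^n$ for all $n\ge1$.
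\end{theorem}

\section{Forms and sheaves of Steinberg type}\label{sec: steinberg}

Let $\cB$ be the stack of torsors under the group scheme defined by $K$. It is isomorphic to the stack of $G$-bundles with Borel reductions at $S$, and is smooth of dimension $b$. The inner product $\langle\cdot,\cdot\rangle$ on functions on $\cB(k_n)$ gives the point $x$ mass $1/|\Aut x|$.

All our complexes are mixed, and $\Ext$ groups are computed over $\bar k$. A \emph{simple sheaf} is a geometrically simple perverse sheaf. If it is stable under $\Fr^n$ we give it a Weil structure over $k_n$ of weight zero. We write $[\cG]$ for the trace function of $\cG$ over $k_n$. We use weights, the decomposition theorem and the trace formula on stacks \cite{BBD,Su}. For $\cF$ simple, on any quasi-compact open substack,
\begin{equation}\label{eq: trace}
\langle[\cG],[\cF]\rangle=\sum_j(-1)^j\tr(\Fr^{-n}\mid\Ext^j(\cG,\cF)).
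\end{equation}
In particular the functions of the simple sheaves on such a substack are asymptotically orthonormal as $n\to\infty$. An \emph{exponential sum} is a function of $n$ of the form $\sum_ja_j\beta_j^n$, with finitely many terms.

Let $E=\dg_\sigma$, let $j:U\to X$ be the inclusion, and put
\[
H^1_!=H^1(\bar X,j_*E)=\operatorname{im}(H^1_c(\bar U,E)\to H^1(\bar U,E)),\qquad L_n=\det(1-\Fr^{-n}\mid H^1_!).
\]
Since the local monodromy is regular unipotent, $\dim H^1_!=2b$ and $L_v(1,\sigma,\Ad)=\Delta_v$ for $v\in S$. By Poincar\'e duality $L_n$ is the complete value $L(1,\sigma,\Ad)$ over $Fk_n$. It is non-zero by purity.

Let $\cA_n$ be the sum of the spaces $\cA^K_{\sigma z^{\deg}}$ over $Fk_n$, for $z\in Z$, and let $\e$ be the orthogonal projection onto it. The $|Z|$ summands are orthogonal. They are twists of one another by characters of $\pi_0(\cB)$.

Let $\Bun_N$ be the stack with $k$-points $N(F)\bs N(\A)/N(\A)\cap K$. It has dimension $\nu$. A root of height $i$ contributes to it the line bundle $\omega_X^i((i-1)S)$, whose $H^1$ vanishes for $i\ge2$. So the residue map $\Bun_N\to\mathbb G_a^r$ is a gerbe under a connected unipotent group. Let $\cP$ be the direct image on $\cB$, with compact supports, of the Artin--Schreier sheaf of $\psi_N$, normalized on $\Bun_N$ to be perverse of weight zero. Then $\langle\varphi,[\cP]\rangle=\pm q^{n\nu/2}\whit(\varphi)$, and Lemma \ref{lem: sum} gives
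\begin{equation}\label{eq: norm}
\|\e[\cP]\|^2=c_n\,q^{-nb}/L_n.
\end{equation}

\subsection{The support of cusp forms}

\begin{lemma}\label{lem: support}
There is a quasi-compact open substack $\cB^\circ\subset\cB$ such that, for all $n$, cusp forms on $\cB(k_n)$ vanish outside $\cB^\circ$, and such that $\Bun_N/T\to\cB^\circ$ is finite and radicial.
\end{lemma}

\begin{proof}
Choose a Galois cover $Y\to\bar X$ of degree prime to $p$, ramified exactly over $S$, with index $h$. One can take the maximal abelian cover of exponent $h$ unramified outside $S$, after first passing to an \'etale double cover if $\deg S=1$. Since $\sigma$ is tame and dense, $g\ge1$ or $\deg S\ge3$. As $h\ge4$, the genus $g_Y$ is at least $2$.

For $v\in S$ the group $K_v$ is the parahoric subgroup of the point $(d_v+1-1/h)\rho^\vee$ of the apartment, and $\omega$ has order $h(d_v+1)-1$ above $v$. So $K$ lies in the group \eqref{eq: K} for $Y$ and $\Sigma=\emptyset$, and contains its Galois invariant unipotent elements. We get a map $\cB\to\Bun_G(Y)$. It sends $\Bun_N$ to bundles of Harder--Narasimhan type $\mu_0=(2g_Y-2)\rho^\vee$. Let $\cB^\circ$ be the locus where the type $\mu$ is at most $\mu_0$. It is open and quasi-compact \cite{Sc}.

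Outside $\cB^\circ$ we have $\langle\alpha,\mu\rangle>2g_Y-2$ for some simple root $\alpha$. Extend the canonical reduction to the maximal parabolic subgroup $Q$ omitting $\alpha$. By uniqueness it is defined over the field of definition of the given point. On $Y$ its unipotent radical $U_Q$ is filtered by vector bundles of slope at least $\langle\alpha,\mu\rangle$. They are semistable because $p>2h$ \cite{IMP}, so their $H^1$ vanishes. Taking Galois invariants, we see that the corresponding group scheme on $X$ has no non-trivial torsors. Hence a function at this point equals its constant term along $Q$. This proves the first claim.

The locus $\mu=\mu_0$ is closed in $\cB^\circ$. After a finite radicial base change it carries the canonical $B$-reduction in families \cite{Sc}. Above $S$ this reduction is fixed by the inertia group, which acts through the regular element $\rho^\vee(\zeta_h)$. So its position relative to the flag is locally constant. Prescribing this position and the associated $T$-bundle is a closed condition, and gives $\Bun_N/T$.
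\end{proof}

\subsection{The projector as a Hecke operator}\label{sec: projector}
Let $T_{V,x}$ be the Hecke operator at $x$ whose Satake transform is the character of $V$. A product $\prod_xT_{V_x,x}$ over finitely many places of $U_{k_n}$ is \emph{neutral} if $Z$ acts trivially on $\bigotimes_xV_x^{\otimes\deg x}$. We use the same word for the corresponding composite of Hecke functors. Neutral operators act on $\cA_n$ by scalars.

\begin{lemma}\label{lem: projector}
On finitely supported functions, $\e$ is a linear combination of neutral operators. Moreover $\|\e[\cP]\|^2$ is a quotient of two exponential sums, with nowhere vanishing denominator.
\end{lemma}

\begin{proof}
Let $A_V$ be the Hecke operator whose eigenvalue on a parameter $\sigma'$ is the coefficient of $t^d$ in $L(U_{k_n},V_{\sigma'}\otimes V_\sigma^\vee,t)$. All the parameters in $L^2(\cB(k_n))$ are tame. Unless $V_{\sigma'}$ and $V_\sigma$ have a common geometric constituent, this $L$-function is a polynomial, of degree bounded independently of $n$ and $\sigma'$.

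Take $d$ large and divisible by $|Z|$, and put $A=\prod_iA_{V_i}$. This is a combination of neutral operators. It kills $\sigma'$ unless $\sigma'$ is geometrically conjugate to $\sigma$, that is, unless $\sigma'=\sigma z^{\deg}$. Thus $A=\lambda_n\e$, where
\[
\lambda_n=\prod_iq^{nd}\det(1-q^{-n}\Fr^n\mid H^1_c(\bar U,\End V_{i,\sigma}))\ne0.
\]
The operator $A_V$ is induced, for all $n$, by a single functor. One applies the Hecke functor with $d$ legs, tensors with $(V_\sigma^\vee)^{\boxtimes d}$, integrates over $U^d$, and takes invariants of the symmetric group. So $\langle A[\cP],[\cP]\rangle$ is an exponential sum.
\end{proof}

\subsection{Old and new sheaves}
Each pair $a$, consisting of a geometric point of $S$ and a simple affine reflection, defines a $\mathbb P^1$-fibration $\pi_a:\cB\to\cB_a$. Let $Y$ now be a point or $U$. A simple sheaf on $\cB\times Y$ is \emph{old} if it is, up to shift, a pullback under some $\pi_a$. Otherwise it is \emph{new}.

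Let $\St_n\subset L^2(\cB(k_n))$ be the subspace killed by averaging over each minimal parahoric subgroup strictly containing $K_v$, for all $v$ above $S$. It consists of the vectors which are of Steinberg type at these places. The Steinberg representation is square-integrable, so it occurs neither in the continuous spectrum nor, by Wallach's argument \cite{Wl}, in the residual spectrum. Thus $\St_n$ is cuspidal. For any function $f$ we write $f^{\St}$ for the projection of $f|_{\cB^\circ}$ to $\St_n$, taken in the variable of $\cB$.

\begin{lemma}\label{lem: new}
\begin{enumerate}
\item If $\cG$ is old and stable under $\Fr^n$, then $[\cG]^{\St}=0$.
\item If $\cG$ is new, then its support meets $\cB^\circ\times Y$, and $[\cG]^{\St}=[\cG]|_{\cB^\circ}+o(1)$ in norm as $n\to\infty$ through the multiples of some integer.
\item Let $\cK$ be a pure complex of weight zero whose new summands lie in perverse degrees $\le j$. Let $m_\cG$ be the multiplicity of a new $\cG$ in degree $j$. Along a suitable sequence of $n$,
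\[
(-1)^jq^{-nj/2}[\cK]^{\St}=\sum_\cG m_\cG[\cG]|_{\cB^\circ}+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $\cG$ is a pullback under all the conjugates of some $\pi_a$. So $[\cG]$ is invariant under a larger parahoric subgroup.

For (2), assume that $S$ splits over $k_n$, and let $e_a$ be the averaging projection of $\pi_a$. Let $f$ be the restriction of $[\cG]$ to a quasi-compact open substack which contains $\cB^\circ$ and meets the support. Then $\|f\|\to1$, and enlarging the substack changes $f$ by $o(1)$. Since $\cG$ is new, $\pi_{a*}\cG$ is perverse and pure of weight zero. Its function has bounded norm on quasi-compact substacks, so $\|e_af\|=o(1)$.

As $r\ge2$, any two of the projections $e_a$ commute or generate the Hecke algebra of a finite dihedral group. In the two-dimensional representations of this algebra, the angle between their kernels has cosine at most $2q^{n/2}/(q^n+1)$. For a fixed number of closed subspaces whose pairwise angles are close to right angles, the distance to the intersection is bounded by a constant times the largest distance to one of them \cite[Theorem 5.1]{Ka}. Hence $f=f^{\St}+o(1)$. Since $f^{\St}$ is supported on $\cB^\circ$, this gives (2).

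For (3), the multiplicity spaces in degree $i$ are pure of weight $i$. Choose $n$ so that the arguments of the eigenvalues of $\Fr^n$ tend to zero.
\end{proof}

\begin{lemma}\label{lem: D}
The restriction of $\cP$ to $\cB^\circ$ is perverse. It has a constituent $\cD$ of weight zero and multiplicity one, and the other constituents are old. Moreover $[\cP]^{\St}=[\cD]^{\St}$ for all $n$.
\end{lemma}

Here and below a simple sheaf on $\cB^\circ$ is identified with its intermediate extension.

\begin{proof}
By Lemma \ref{lem: support} we may work on $\Bun_N/T$, a unipotent gerbe over $(\mathbb G_a/\mathbb G_m)^r$. On $\mathbb G_a/\mathbb G_m$ the direct image of the normalized Artin--Schreier sheaf is perverse. Its constituents are the skyscraper at the origin, of weight zero, and the constant sheaf. So the constituents of $\cP$ are the constant sheaves on the coordinate subspaces. Let $\cD$ be the one at the origin.

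Summing over the $i$-th coordinate computes a constant term along the $i$-th maximal parabolic subgroup. The other constituents are therefore orthogonal to cusp forms. They are old by Lemma \ref{lem: new}(2).
\end{proof}

\section{Hecke eigensheaves}

\subsection{A pure averaging functor}
The Hecke stack of $\cB$ extends over all of $X$, with affine flag varieties as fibres over $S$ \cite{Ga1}. For an irreducible $V$, take the product of the Satake sheaf of $V$ with $V_\sigma^\vee[1](\frac12)$ over $U$, and form its intermediate extension. This kernel defines an endofunctor $\cT_V$ on complexes on $\cB$, in which we also integrate over $X$.

Both projections from the support of the kernel to $\cB$ are projective, and locally trivial together with the kernel. So $\cT_V$ preserves purity and has right adjoint $\cT_{V^\vee}$. By the relative hard Lefschetz theorem, it sends a simple sheaf to a complex whose perverse cohomology is symmetric about degree zero. Put
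\[
\Theta=\cT_{V_1}\cdots\cT_{V_r}\cT_{V_r^\vee}\cdots\cT_{V_1^\vee}.
\]
This functor is self-adjoint and preserves the components of $\cB$. On functions it is a self-adjoint Hecke operator, so it preserves $\St_n$. By Lemma \ref{lem: new} it sends old sheaves to sums of shifts of old sheaves.

\begin{lemma}\label{lem: theta}
On $\St_n$ we have $\Theta=q^{nr}(\e+O(q^{-n/2}))$ in operator norm. On $\cA_n$ the operator $\Theta$ is a scalar.
\end{lemma}

\begin{proof}
Up to sign, $\cT_V$ acts on functions by
\[
q^{-n/2}\Big(\sum_{x\in U(k_n)}\overline{\tr V_\sigma(\Fr_x)}\,T_{V,x}+\sum_{s\in S(k_n)}T_s\Big),
\]
where $T_s$ is the function of a fixed perverse sheaf of weights $\le0$ on the affine flag variety. A Kazhdan--Lusztig basis element of positive length kills a Steinberg vector. So $T_s=O(1)$ on $\St_n$.

The parameter $\sigma'$ of an eigenform in $\St_n$ is tame and pure by Lemma \ref{lem: tempered}. By \cite{De} the first sum acts on it by $O(q^{n/2})$, uniformly, with an additional term of modulus $q^n$ when $V_{\sigma'}\cong V_\sigma$ geometrically. This happens for all $V_i$ exactly when $\sigma'=\sigma z^{\deg}$. The first claim follows.

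The space $\cA_\sigma$ is isotypic, of a type with a single line of $K$-fixed vectors. Also $\Theta$ commutes with twisting by characters of $\pi_0(\cB)$. This gives the second claim.
\end{proof}

By Lemmas \ref{lem: new} and \ref{lem: theta}, if $\cG$ is new then the new summands of $\Theta\cG$ lie in degrees $\le2r$. Let $\fF$ be the set of new $\cG$ for which the degree $2r$ occurs.

\subsection{Properties of $\fF$}
Let $H$ be the Hecke functor of $\dg$, from $\cB$ to $\cB\times U$.

\begin{proposition}\label{prop: eigen}
Let $\cF\in\fF$.
\begin{enumerate}
\item We have $\Ext^*(\cF,\cG)=\Ext^*(\cG,\cF)=0$ for every old $\cG$. The stalks and costalks of $\cF$ vanish outside $\cB^\circ$.
\item We have $H\cF\cong\cF\boxtimes E$. A neutral Hecke functor sends $\cF$ to a sum of copies of $\cF$.
\item We have $\Theta\cF\cong\cF\otimes M$, where $M$ lies in degrees $[-2r,2r]$ and $\dim M^{\pm2r}=1$.
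\item We have $[\cF]\in\cA_n$ for all large $n$ such that $\cF$ is stable under $\Fr^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1.} By Lemmas \ref{lem: new} and \ref{lem: theta}, the new multiplicities of $\Theta\cF$ in degree $2r$ satisfy $\sum m_\cG^2\le1$. So there is exactly one such summand, and $\|\e[\cF]\|\to1$ along sufficiently divisible $n$. Thus
\begin{equation}\label{eq: close}
[\cF]^{\St}=\e[\cF]+o(1).
\end{equation}
The operators $T_{\dg,x}$ have norm at most $\dim\dg$ on $\St_n$, and act on $\cA_n$ by $\tr E(\Fr_x)$. Apply Lemma \ref{lem: new} with $Y=U$. It shows that $\cF\boxtimes E$ is a direct summand of $H\cF$, and that the other summands are old.

\emph{Step 2.} We claim that $\pi_{a*}\cF=0$ for all $a$. Let $s$ be the point underlying $a$. Let $C_a$ be the intersection complex of the corresponding line in the affine flag variety, so that $C_a*\cF$ is a shift of $\pi_a^*\pi_{a*}\cF$. By Step 1, $(C_a*\cF)\boxtimes E$ is a summand of $H(C_a*\cF)$. The nearby cycles of the latter at $s$ are $(\cZ*C_a)*\cF$, where $\cZ$ is the central sheaf of $\dg$ \cite{Ga1}. The monodromy operator $\mathsf N$ satisfies $\mathsf N^{2h-2}\ne0$ on $E$. So it is enough to show that $\mathsf N^{2h-2}=0$ on $\cZ*C_a$.

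The perverse sheaf $\cZ*C_a$ is the sheaf of nearby cycles of a pure sheaf. By Gabber's theorem \cite[\S5.1]{BB}, its monodromy filtration is its weight filtration. If its top weight is $w$, its function over $k_n$ has $L^2$-norm of order $q^{nw/2}$ along a suitable sequence.

On the other hand, $[\cZ]$ acts on an irreducible Iwahori-spherical representation by the trace of its Satake parameter on $\dg$. A tempered such representation on which $[C_a]\ne0$ is not a twist of the Steinberg representation. By \cite{KL} its parameter has real part $h_0/2$, where $h_0$ is the neutral element of a non-regular $\mathfrak{sl}_2$-triple. The eigenvalues of $h_0$ on $\dg$ are at most $2h-3$. The Plancherel formula now gives $w\le2h-3$, which proves the claim.

\emph{Step 3.} By adjunction $\cF$ is orthogonal on both sides to old sheaves. Let $i$ be the inclusion of the complement of $\cB^\circ$. If $i^*\cF\ne0$, its top perverse cohomology has weights bounded above, hence a simple quotient. This quotient is old by Lemma \ref{lem: new}(2), a contradiction. Dually $i^!\cF=0$. This proves (1), and shows that $[\cF]\in\St_n$.

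Hecke functors over $U$ commute with $\pi_{a*}$, so they create no old summands from $\cF$. Hence $H\cF\cong\cF\boxtimes E$. A neutral operator is bounded on $\St_n$ and scalar on $\cA_n$. So \eqref{eq: close} and Lemma \ref{lem: new}(3) give the rest of (2).

By (2) and Lemma \ref{lem: projector}, $\e[\cF]$ is a multiple of $[\cF]$. By \eqref{eq: close} we get $[\cF]\in\cA_n$ for large, sufficiently divisible $n$. For these $n$ it is an eigenfunction of $\Theta$. Since $\Theta\cF$ is pure, this implies (3).

By (3), for every $n$ for which it is defined, $[\cF]$ is an eigenfunction of $\Theta$ with eigenvalue of modulus $q^{nr}(1+o(1))$. Lemma \ref{lem: theta} then gives (4).
\end{proof}

\section{Extensions between eigensheaves}

In this section we show that each $\cF\in\fF$ has many self-extensions. They are the source of the adjoint $L$-value.

\subsection{A commutator relation}
We ignore Tate twists in this subsection. Let $\cL$ be the line bundle on $\Bun_G$ with fibres $\det R\Gamma(X,\operatorname{ad}\cE)$. On the stack of modifications $\cE_0\dashrightarrow\cE_1$, the first Chern class of $\cL(\cE_1)\otimes\cL(\cE_0)^{-1}$ defines a natural transformation $\epsilon:H\to H[2]$.

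Let $\cS$ be the Satake sheaf of $\dg\boxtimes\dg$ on the Hecke stack of $\Bun_G$ with two legs $(x,y)\in X^2$. It is the direct image from either of the two iterated Hecke stacks. The Chern class of the modification at $x$ gives two classes $\epsilon',\epsilon''\in\Ext^2(\cS,\cS)$, according to whether this modification comes first or second.

The two classes agree off the diagonal $\delta$. The sheaf $\cS$ is locally acyclic over $X^2$, so $\delta^!\cS[2]=\delta^*\cS$, and this is the Satake sheaf of $\dg\otimes\dg$. Hence, over each component of $\Bun_G$,
\begin{equation}\label{eq: commutator}
\epsilon'-\epsilon''=[\delta]\cdot\Omega\qquad\text{for some }\Omega\in(\End\dg\otimes\End\dg)^{\dG}.
\end{equation}
The right side means restriction to the diagonal, followed by $\Omega$ and the Gysin map. We regard $\dg$ as an orthogonal direct summand of $\End\dg$.

\begin{lemma}\label{lem: commutator}
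The component of $\Omega$ in $\dg\otimes\dg$ is a non-zero multiple of the Casimir tensor.
\end{lemma}

\begin{proof}
Restrict to the fibre over a $T$-bundle $\cE_0$. For a weight $\mu$, consider the locus where the degree of the induced $B$-reduction changes by $\mu$. The direct image of $\cS$ from this locus to $X^2$, with compact supports, is the constant sheaf $(\dg\otimes\dg)_\mu$ in a single degree \cite{MV}. Each term of \eqref{eq: commutator} acts on it, and has a trace in $H^2(\bar X^2)$.

On either iterated stack, the inverse image of the locus is stratified by the changes $\mu_1$ at $x$ and $\mu_2$ at $y$. This filters the constant sheaf, with graded pieces $\dg_{\mu_1}\otimes\dg_{\mu_2}$. The value of $\cL$ on a $B$-bundle is its value on the associated $T$-bundle. So $\epsilon'$ and $\epsilon''$ act on their graded pieces by the classes of
\[
\cL(\cE_0(\mu_1x))\otimes\cL(\cE_0)^{-1}\quad\text{and}\quad
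\cL(\cE_0(\mu_1x+\mu_2y))\otimes\cL(\cE_0(\mu_2y))^{-1}.
\]
The quotient of these line bundles is the product, over all roots $\beta$, of the Deligne pairings of $\mathcal O(\langle\beta,\mu_1\rangle x)$ and $\mathcal O(\langle\beta,\mu_2\rangle y)$. Its class is $\kappa(\mu_1,\mu_2)[\delta]$, where $\kappa$ is the Killing form. Since $[\delta]\ne0$, we obtain for $t\in\widehat T$
\[
\tr(\Omega\cdot t\otimes t)=\pm\sum_{\mu_1,\mu_2}\kappa(\mu_1,\mu_2)\,t^{\mu_1+\mu_2},
\]
where the weights of $\dg$ are counted with multiplicity.

At $t=1$ this gives $\tr\Omega=0$. By Schur's lemma both partial traces of $\Omega$ vanish. Now differentiate twice in a real direction $u\ne0$. We get $\tr(\Omega\cdot u\otimes u)=\pm\kappa(\mu_u,\mu_u)$, where $\mu_u=\sum_\mu\mu(u)\mu\ne0$. This number is non-zero.
\end{proof}

\subsection{The Yoneda algebra}

\begin{proposition}\label{prop: ext}
Let $\cF\in\fF$. Then $\Ext^{2b}(\cF,\cF)\ne0$. Suppose that $\Ext^j(\cF,\cF')=0$ for all $j>2b$ and all $\cF'\in\fF$. Then $\Ext^*(\cF,\cF')=0$ for $\cF'\ne\cF$ in $\fF$, and
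\[
\Ext^*(\cF,\cF)\cong\textstyle\bigwedge^*H^1_!,
\]
compatibly with any power of Frobenius which fixes $\cF$.
\end{proposition}

\begin{proof}
Write $H_x$ and $H_y$ for $H$ on the two legs. The interchange $H_xH_y\cF\cong H_yH_x\cF$ is a scalar $s$ times the evident map, since $\cF\boxtimes E\boxtimes E$ is simple. As $\dg$ is a summand of $\dg\otimes\dg$, fusion gives $s^2=s$, so $s=1$. It follows that the Hecke functors of $\dG/Z$ act on $\cF$ through a $\dG/Z$-local system, with adjoint local system $E$. The summand $\dg\subset\End\dg$ gives a summand of $\End E$. It is the Lie algebra of the monodromy group, hence is $E$ with its Weil structure.

For $\alpha\in\Ext^j(\cF,\cF')$ the K\"unneth formula gives
\[
H(\alpha)=\alpha^0+\alpha^1\in\Ext^j(\cF,\cF')\oplus\big(\Ext^{j-1}(\cF,\cF')\otimes H^1(\bar U,\End E)\big).
\]
At a fixed point $x$, both the identity functor and $H_x$ are direct summands of $H_xH_x$. Apply naturality to these two inclusions. The first shows that $(\alpha^0)^0$ is a non-zero multiple of $\alpha$. If $\cF'=\cF$, the two together show that $\alpha=(\alpha^0)^0=\alpha^0$.

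Let $\partial\alpha$ be the component of $\alpha^1$ in $\Ext^{j-1}\otimes H^1(\bar U,E)$. Since $H$ is a functor,
\[
\partial(\alpha\beta)=(\partial\alpha)\beta^0+\alpha^0(\partial\beta),
\]
with the usual sign rule. The symmetry between the two legs shows that the components of $\partial$ anticommute on $\Ext^*(\cF,\cF)$.

Apply \eqref{eq: commutator} to $\cF$ over $U^2$. The class $\epsilon'$ becomes $H_y(\epsilon_\cF)$, and $\epsilon''$ becomes $\epsilon_\cF\boxtimes1$. Let $\xi\in\Ext^1(\cF,\cF)\otimes H^1(\bar U,E)$ be the corresponding component of $\epsilon_\cF$. Compare components in $H^1(\bar U,E)^{\otimes2}$. By Lemma \ref{lem: commutator}, $(\partial\otimes1)\xi$ is a non-zero multiple of the class of the diagonal with Casimir coefficient. Under Poincar\'e duality this class is the natural map $H^1_c\to H^1$. Hence
\[
\partial(\Ext^1(\cF,\cF))\supset H^1_!.
\]

Choose $\xi_1,\dots,\xi_{2b}$ which map to a basis of $H^1_!$, and components $\partial_i$ of $\partial$ with $\partial_i\xi_j=\delta_{ij}$. Let $\alpha\ne0$ be either a class of minimal degree in $\Ext^*(\cF,\cF')$, or a class in $\Ext^*(\cF,\cF)$ killed by all the $\partial_i$. Applying $\partial_1\cdots\partial_{2b}$ shows that
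\[
\alpha\,\xi_1\cdots\xi_{2b}\ne0.
\]
The case $\alpha=1$ is the first assertion.

Under the vanishing hypothesis, such an $\alpha$ must have degree zero. This excludes $\cF'\ne\cF$. It also shows that $\partial$ maps $\Ext^1(\cF,\cF)$ isomorphically onto $H^1_!$, and that $\xi_i\xi_j+\xi_j\xi_i=0$. The resulting map $\bigwedge^*\Ext^1\to\Ext^*$ is injective. It is surjective because the $j$-fold products of the $\partial_i$ embed $\Ext^j$ in a space of dimension $\binom{2b}{j}$.
\end{proof}

\section{The Whittaker coefficient}

\subsection{Concentration in one degree}
By Lemma \ref{lem: D} and Proposition \ref{prop: eigen}(1), we have $\Ext^*(\cP,\cF)=\Ext^*(\cD,\cF)$ for $\cF\in\fF$. We call $\cF$ \emph{generic} if this space is non-zero.

\begin{lemma}\label{lem: artin}
For $\cF\in\fF$ and $j>b$ we have $\Ext^j(\cD,\cF)=0$.
\end{lemma}

\begin{proof}
Fix a point $x$ of $U$ and a dominant weight $\lambda$ of $\dG/Z$. Twisting the $T$-bundle of $\Bun_N$ by $-\lambda x$ gives a stack $p_\lambda:\Bun_N^\lambda\to\cB$, of dimension $\nu_\lambda$, and a complex $\cP_\lambda$ defined like $\cP$. The Hecke functor of $\lambda$ at $x$ sends $\cP$ to $\cP_\lambda$. This is the geometric Casselman--Shalika formula \cite[Theorem 1]{FGV1}, which is local at $x$. By Proposition \ref{prop: eigen}(2), $\Ext^j(\cP_\lambda,\cF)$ is a sum of a positive number of copies of $\Ext^j(\cP,\cF)$.

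If $\lambda$ is sufficiently regular, the root line bundles have no sections, and $\Bun_N^\lambda$ is an affine space. The map $p_\lambda$ is a representable map between smooth stacks, of relative dimension $\nu_\lambda-b$. So $p_\lambda^*\mathbb D\cF[\nu_\lambda]$ lies in perverse degrees $\ge-b$. By Artin's vanishing theorem, the compactly supported cohomology of its Artin--Schreier twist lies in degrees $\ge-b$. This cohomology is dual to $\Ext^*(\cP_\lambda,\cF)$.
\end{proof}

\begin{proposition}\label{prop: generic}
There are finitely many generic $\cF\in\fF$. For each of them $\Ext^*(\cD,\cF)$ is concentrated in degree $b$ and is pure of weight $b$. Moreover $\Ext^j(\cF,\cF')=0$ for all $j>2b$ and $\cF'\in\fF$.
\end{proposition}

\begin{proof}
Let $a$ be the least degree such that $\Ext^a(\cD,\cF)\ne0$ for some $\cF\in\fF$, and take any such $\cF$. Then $0\le a\le b$. Fix $d>b$ and put $D=2rd$. By self-adjointness and Proposition \ref{prop: eigen}(3), for every $\cF'\in\fF$,
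\begin{equation}\label{eq: range}
\Ext^j(\Theta^d\cD,\cF')=0\qquad\text{unless }a-D\le j\le b+D.
\end{equation}
For $\cF'=\cF$ and $j=a-D$, this group is $\Ext^a(\cD,\cF)$ tensored with a line of weight $-D$.

The complex $\Theta^d\cD$ is a sum of shifts of simple sheaves. The old ones do not contribute. A new summand outside $\fF$ arises through a chain of $d$ new sheaves outside $\fF$, so it has degree at most $D-d$. It contributes only to $\Ext^j$ with $j\ge d-D>a-D$. A summand in $\fF$ has degree at most $D-a$, by \eqref{eq: range}.

It follows that $\Ext^{a-D}(\Theta^d\cD,\cF)$ is dual to the multiplicity space of $\cF$ in degree $D-a$. This space is therefore non-zero, and $\Ext^a(\cD,\cF)$ is pure of weight $a$.

By symmetry $\cF$ is also a summand in degree $a-D$. So if $\Ext^t(\cF,\cF')\ne0$, then \eqref{eq: range} gives $t+D-a\le b+D$, that is,
\[
t\le a+b.
\]
Proposition \ref{prop: ext} allows $t=2b$. Hence $a=b$. By Lemma \ref{lem: artin} every generic sheaf now attains the minimum, so the argument applies to all of them. They are new summands of $\Theta^d\cD$, hence finite in number.
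\end{proof}

\subsection{Proof of Theorem \ref{thm: power sum}}
Let $n$ be large, and put
\[
\varphi_n=\e[\cD]-L_n^{-1}\sum_\cF\langle[\cD],[\cF]\rangle\,[\cF]\in\cA_n,
\]
where $\cF$ runs over the generic sheaves stable under $\Fr^n$. By \eqref{eq: trace} and Propositions \ref{prop: ext} and \ref{prop: generic}, each such $[\cF]$ has square norm $L_n$ and is orthogonal to the functions of the other members of $\fF$. Therefore $\varphi_n$ is orthogonal to $[\cF']$ for any given $\cF'\in\fF$, once $n$ is large. Also
\[
\|\varphi_n\|^2=\|\e[\cD]\|^2-L_n^{-1}\sum_\cF|\langle[\cD],[\cF]\rangle|^2.
\]

Let $\alpha_1,\dots,\alpha_m$ be the eigenvalues of Frobenius on $\bigoplus_\cF\End(\Ext^b(\cD,\cF))$, where the sum is over all generic $\cF$. They have modulus one. By \eqref{eq: trace}, \eqref{eq: norm} and Lemma \ref{lem: D},
\begin{equation}\label{eq: error}
\|\varphi_n\|^2=q^{-nb}L_n^{-1}\Big(c_n-\sum_j\alpha_j^n\Big).
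\end{equation}

Let $\theta_n\sim q^{nr}$ be the scalar of Lemma \ref{lem: theta}. For any fixed $d$,
\[
\theta_n^d\|\varphi_n\|^2=\langle[\Theta^d\cD],\varphi_n\rangle.
\]
Only the new summands outside $\fF$ contribute to the right side, and they have degree at most $(2r-1)d$. Hence $\|\varphi_n\|=O_d(q^{-nd/2})$ for every $d$.

By Lemma \ref{lem: projector}, the right side of \eqref{eq: error} is for all $n\ge1$ a quotient of exponential sums with nowhere vanishing denominator. Its numerator decays faster than any exponential, so it vanishes identically. \qed

\part{Congruences}\label{part: two}

\section{The unramified case}

We recall what we need from \cite[Introduction]{GR}, together with the theorem of \cite{O1} that no component is missing there. Assume that $\omega_X$ has a square root over $k$.
\begin{itemize}
\item There is an equivalence $\operatorname{Shv}_{\rm Nilp}(\Bun_G)\cong\operatorname{IndCoh}_{\rm Nilp}(\operatorname{LS}^{\rm restr}_{\dG})$, compatible with Frobenius and with the Hecke functors. It takes $R\operatorname{Hom}(\cP,\cdot)$ to global sections, up to a shift and a Tate twist.
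\item The compact objects of $\operatorname{Shv}_{\rm Nilp}(\Bun_G)$ are compact in $\operatorname{Shv}(\Bun_G)$.
\item The finitely supported functions on $\Bun_G(k)$ are the sections of the dualizing sheaf on the stack of Weil local systems, compatibly with Hecke and excursion operators.
\end{itemize}

\begin{proposition}\label{prop: unramified}
Under this assumption, if $\tau$ is dense and everywhere unramified, then $c(\tau)\in q^{\Z}$.
\end{proposition}

\begin{proof}
The component of $\tau$ in $\operatorname{LS}^{\rm restr}_{\dG}$ is the product of the classifying stack of $Z$ and a formal disc $\operatorname{Spf}\Lambda$ with tangent space $H^1(\bar X,\dg_\tau)$. Let $\cF$ correspond to the residue field of $\Lambda$, with trivial action of $Z$. It is compact and stable under Frobenius. The space $\Ext^*(\cP,\cF)$ is a line, and $\Ext^*(\cF,\cF)=\bigwedge^*H^1(\bar X,\dg_\tau)$.

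We claim that $\cF$ is a shift of a simple sheaf. Take a simple quotient of its top perverse cohomology. It corresponds to a torsion complex $M$ of $\Lambda$-modules such that $\Ext^*_\Lambda(\Ql,M)$ is finite-dimensional. In particular $M$ is bounded. Since $\End M=\Ql$, the maximal ideal kills the cohomology of $M$. Since $M$ has no negative self-extensions, it lies in one degree. So $M$ is a shift of the residue field, and the claim follows.

Normalize $\cF$ to be perverse of weight zero. Its function has finite support, contained in the component of $\Bun_G$ which carries $\cP$. Neutral operators act on it by the eigenvalues of $\tau$. The proof of Lemma \ref{lem: projector}, with $U$ the complement of a point, gives $\e[\cF]=[\cF]$.

By purity, $\tau$ is a reduced isolated point of the stack of Weil local systems. Hence $\dim\cA_\tau^K=1$, and $\e$ has rank one on the functions on each component. Therefore
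\[
\|\e[\cP]\|^2=|\langle[\cP],[\cF]\rangle|^2/\|[\cF]\|^2.
\]
By \eqref{eq: trace} the denominator is $L(1,\tau,\Ad)$. The numerator lies in $q^\Z$, because a mixed line has an integral weight. Now use \eqref{eq: norm}, which also holds for $\Sigma=\emptyset$.
\end{proof}

\section{Cyclic covers of large prime degree}

Let $\sigma$ and $c_n$ be as in Part \ref{part: one}. The numbers $c_n$ are algebraic by \eqref{eq: norm}, since the Hecke eigenvalues and $L_n$ are algebraic. They depend only on the Frobenius classes of $\sigma$. We may therefore compute them using any member of the compatible system of $\sigma$. All members have the same type of local monodromy.

\begin{proposition}\label{prop: congruence}
Let $\ell$ be large in terms of $G$. Assume that $\Z_\ell$ contains $q^{1/2}$ and the $p$-th roots of unity, and that the $\ell$-adic member of the system has image $\dG(\Z_\ell)$. Then $c_n\equiv1$ modulo the maximal ideal of $\overline{\Z}_\ell$, for all sufficiently divisible $n$.
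\end{proposition}

The proof occupies \S\S\ref{sec: kuznetsov}--\ref{sec: determinants}. From now on $\sigma$ denotes the $\ell$-adic member, and $\bar\sigma$ its reduction.

Let $X'\to X$ be obtained by extracting an $\ell$-th root of a function with simple zeros at $S$. Let $\Sigma\supset S$ be its branch locus. Replace $k$ by $k_n$, with $n$ so divisible that $q\equiv1\pmod\ell$, the points of $\Sigma$ are rational, and $\omega_{X'}$ has a rational square root. The function field $F'$ of $X'$ is then Galois over $F$, with group $C$ of order $\ell$. We mark objects on $X'$ with a prime.

Since $\dG(\FF_\ell)$ is perfect, $\bar\sigma$ is still surjective on the geometric Galois group of $F'$. Unipotent elements of $\dG(\FF_\ell)$ have order dividing $\ell$. So \emph{the restriction of $\bar\sigma$ to $F'$ is everywhere unramified}.

\subsection{The Kuznetsov functional}\label{sec: kuznetsov}
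Define $K$ and $K'$ by \eqref{eq: K}, using $\Sigma$ and $\omega$ on $X$ and their inverse images on $X'$. At the places of $\Sigma$, replace the Iwahori subgroup by its largest subgroup of pro-order prime to $\ell$. Call the resulting groups $K^\flat$ and $K'^\flat$. If $w$ lies over $v\in\Sigma$, then $d_w+1=\ell(d_v+1)$. Hence $K'^\flat$ is stable under $C$, and its fixed points are $K^\flat$.

Let $\phi$ be the function supported on $N(\A)K^\flat$ with $\phi(u\kappa)=\psi_N(u)$. For a Hecke operator $\eta$ put
\[
\mathbf K(\eta)=\int_{N(F)\bs N(\A)}\ \sum_{\gamma\in N(F)\bs G(F)}(\eta\phi)(\gamma u)\,\psi_N(u)^{-1}\,du.
\]
Define $\mathbf K'$ on $X'$ in the same way. If $\eta$ acts as a sum of multiples of orthogonal projections onto cusp forms $\varphi$ of norm one, then unfolding gives
\begin{equation}\label{eq: spectral}
\mathbf K(\eta)=q^{\nu}\sum_\varphi\eta(\varphi)\,|\whit(\varphi)|^2\qquad(\vol K^\flat=1).
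\end{equation}

Let $\cH$ be the spherical Hecke algebra over $\Z_\ell$ at the places of $F'$ which are split over $F$. Multiplying the factors above each place gives a homomorphism $\eta\mapsto\eta_F$ to the Hecke algebra of $F$. It corresponds to restriction of parameters. Put $\Nm\eta=\prod_{c\in C}c(\eta)$.

\begin{lemma}\label{lem: smith}
For $\eta\in\cH$ we have $\mathbf K'(\Nm\eta)\equiv\mathbf K(\eta_F)\pmod\ell$.
\end{lemma}

\begin{proof}
The norm is additive modulo traces from $C$, and $\mathbf K'$ is $C$-invariant. So both sides are linear modulo $\ell$, and we may take $\eta$ to be a pure tensor. The restriction of $(\Nm\eta)\phi'$ to $G(\A)$ is then $(\eta_F\phi)^\ell$. At split places this is clear. At the others it follows from $\psi'_N=\psi_N^\ell$ on $N(F_v)$, and from the triviality of $H^1(C,\cdot)$ on the pro-$p$ group $N(F'_w)\cap K'_w$.

Choose a $C$-stable compact open subgroup $N_1\subset N(\A')$ so large that $N_1$ and $N_1^C$ surject onto the two adelic quotients of $N$. The integral over $F'$ is the average of a $C$-invariant function over a finite $p$-group quotient of $N_1$. Free orbits of $C$ contribute zero modulo $\ell$, both to the sum and to the order of the group. So the integral is congruent to the average over $N_1^C$.

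For $u\in N(\A)$ the sum over $\gamma$ reduces in the same way to the fixed cosets. These are the elements of $N(F)\bs G(F)$. Finally $x^\ell\equiv x$ for $x\in\Z_\ell$.
\end{proof}

\subsection{Deformation rings}
Let $R$ and $R'$ be the universal deformation rings of $\bar\sigma$ over $F$ and $F'$, for deformations unramified outside $\Sigma$. There is a restriction map $R'\to R$, which we also write $t\mapsto t_F$.

These rings are finite and flat over $\Z_\ell$, and so is the everywhere unramified deformation ring over $F'$. This is a consequence of de Jong's conjecture, proved by Gaitsgory; see \cite{dJ,Ga2} and \cite[\S5]{BHKT}. In particular $\bar\sigma$ has an everywhere unramified lift $\tau$ over $F'$ in characteristic zero.

The lift $\tau$ is dense. Indeed its adjoint representation is irreducible, so its image is dense or finite. For large $\ell$ a finite image is excluded by Jordan's theorem.

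\begin{lemma}\label{lem: rings}
The formula \eqref{eq: spectral}, summed over the cusp forms whose parameters lift $\bar\sigma$, defines $\Z_\ell$-linear maps $\mathbf K:R\to\Z_\ell$ and $\mathbf K':R'\to\Z_\ell$. They satisfy $\mathbf K'(\Nm t)\equiv\mathbf K(t_F)\pmod\ell$.
\end{lemma}

\begin{proof}
We take $\ell$ so large that, as a representation of $\dG(\FF_\ell)$, the Lie algebra $\dg$ is absolutely irreducible, has $H^1=0$, and has a unique invariant bracket up to scalar. The split places have density one in $F'$.

First, the Satake map $\cH\to R'$ is surjective. It suffices to show that a non-trivial first order deformation changes some invariant of some element. Its cocycle is non-zero on $\ker\bar\sigma$, and therefore maps $\ker\bar\sigma$ onto $\dg$. The adjoint quotient is smooth at a regular semisimple element $\bar\sigma(\gamma)$. So the invariants change somewhere on $\gamma\ker\bar\sigma$.

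Let $\fm\subset\cH$ be the maximal ideal of $\bar\sigma$. A residual parameter of $F'$ with eigenvalues $\fm$ is conjugate to $\bar\sigma$. To see this, note that the adjoint representations are isomorphic, by a map which can be scaled to preserve brackets. So the parameter is $\vartheta(\bar\sigma)\chi$, with $\vartheta\in\Aut\dG$ and $\chi$ central. The character $\chi$ is trivial on $\ker\bar\sigma$, hence trivial. Then $\vartheta$ fixes the fundamental characters, so it is inner. A residual parameter of $F$ which restricts to $\bar\sigma$ on $F'$ is $\bar\sigma$, since $\ell\nmid|Z|$.

Let $\cH$ act on the forms of both levels $K^\flat$ and $K'^\flat$. Each non-cuspidal family gives a finite homomorphism $\cH\to O[Z(\widehat M)^\circ]$, with $O$ finite over $\Z_\ell$. Its kernel is not contained in $\fm$, because $\Ad\bar\sigma$ is irreducible. So some element outside $\fm$ kills the non-cuspidal spectrum. On cusp forms $\cH$ acts through a finite $\Z_\ell$-algebra. Hence there is $\eta_0\in\cH$ which acts at both levels as the orthogonal projection onto the cusp forms with eigenvalues congruent to $\fm$.

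The required maps are induced by $\eta\mapsto\mathbf K'(\eta_0\eta)$ and $\eta\mapsto\mathbf K((\eta_0\eta)_F)$. Here $R'\to R$ is surjective, since restriction is injective on $H^1(\cdot,\dg)$. The congruence is Lemma \ref{lem: smith} for $\eta_0\eta$.
\end{proof}

\subsection{The adjoint $L$-value as a determinant}\label{sec: determinants}
The deformation ring of $\bar\sigma$ on the affine curve $\bar X\setminus\Sigma$ is a power series ring $\Z_\ell[[x]]$. Frobenius acts on it, and $R=\Z_\ell[[x]]/(f)$ with $f_i=x_i-\Fr^{-1}x_i$ \cite{dJ}.

Let $\upsilon$ be a point of $R$ in characteristic zero. Write $f=A\cdot(x-x(\upsilon))$ for a square matrix $A$, and put $t_\upsilon=\det A$. By Cramer's rule $t_\upsilon$ vanishes at the other points of $R$. Its value at $\upsilon$ is
\[
\det(1-\Fr^{-1}\mid H^1(\bar X\setminus\Sigma,\dg_\upsilon))=L^\Sigma(1,\upsilon,\Ad).
\]

The image of $t_\upsilon$ in $R\otimes\overline\FF_\ell$ depends neither on $\upsilon$ nor on $A$. Indeed all the matrices satisfy $f=Ax$ after reduction. Their rows then differ by Koszul relations among the $x_i$, and such a change alters the determinant by an element of $(f)$.

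Suppose that $\upsilon$ is admissible. A cusp form of level $K^\flat$ with parameter $\upsilon$ has local components in principal series, whose characters are unramified by \cite{GL}. So it lies in $\cA_\upsilon^K$. Lemma \ref{lem: sum} and \eqref{eq: spectral} give
\begin{equation}\label{eq: value}
\mathbf K(t_\upsilon)=c(\upsilon)\,q^{-b}\,u_0,\qquad
u_0=|Z|^{-1}\prod_{v\in\Sigma}\big(\Delta_v\,[K_v:K_v^\flat]\big)^{-1}.
\end{equation}
The index $[K_v:K^\flat_v]$ is the $\ell$-part of $(q-1)^r$. As $\ell>h$, the number $u_0$ is an $\ell$-adic unit.

All this applies to $X'$ as well, with elements $t'_\upsilon$. The unit $u_0$ is the same there, because the cover is totally ramified at $\Sigma$.

\begin{lemma}\label{lem: determinant}
We have $\mathbf K'(t'_\sigma)\equiv\mathbf K(t_\sigma)\pmod\ell$.
\end{lemma}

\begin{proof}
The cohomology of $\Ad\bar\sigma$ on $\bar X'\setminus\Sigma$ is computed by a perfect complex of $\FF_\ell[C]$-modules, and is concentrated in degree one. So it is a free $\FF_\ell[C]$-module. Its invariants are the cohomology on $\bar X\setminus\Sigma$. We can therefore choose coordinates $y_{i,c}$, for $c\in C$, on the geometric deformation space of $X'$, which vanish at $\sigma$ and are permuted freely by $C$. Their restrictions $x_i$ are independent of $c$, and are coordinates for $X$.

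Frobenius commutes with $C$. So we can choose the matrix $A'$ equivariantly, and then $t'_\sigma=\det A'$ is $C$-invariant. On setting $y_{i,c}=x_i$, the matrix $A'$ becomes block circulant. The sum of its blocks along a row is a possible choice of $A$. Filtering $\FF_\ell[C]$ by the powers of its augmentation ideal, we find
\[
t'_\sigma|_{y_{i,c}=x_i}\equiv(\det A)^\ell=t_\sigma^\ell\pmod\ell.
\]

An invariant monomial in $y$ is the norm of a monomial in the $y_{i,1}$. The other monomials lie in free orbits. Hence $t'_\sigma\equiv\Nm t_1+\sum_cc(t_2)$ modulo $\ell$, for some $t_1$ and $t_2$. Restricting gives $(t_1)_F^\ell\equiv t_\sigma^\ell$ in $\FF_\ell[[x]]$, so $(t_1)_F\equiv t_\sigma$. By Lemma \ref{lem: rings},
\[
\mathbf K'(t'_\sigma)\equiv\mathbf K'(\Nm t_1)\equiv\mathbf K(t_\sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: congruence}]
Recall that $q\equiv1\pmod\ell$. By \eqref{eq: value}, Lemma \ref{lem: determinant} and the independence of the reduction of $t'_\upsilon$,
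\[
c(\sigma)u_0\equiv\mathbf K(t_\sigma)\equiv\mathbf K'(t'_\sigma)\equiv\mathbf K'(t'_\tau)\equiv c(\tau)u_0.
\]
By Proposition \ref{prop: unramified} on $X'$, the number $c(\tau)$ is a power of $q$. So it is congruent to $1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: c}}
We return to the original field of constants. By Theorem \ref{thm: power sum}, $c_n=\sum_{j=1}^m\alpha_j^n$. The $c_n$ are algebraic, so the $\alpha_j$ are algebraic by Newton's identities.

There are infinitely many primes $\ell$ as in Proposition \ref{prop: congruence}. Choose one with $\ell>m+1$ at which all the $\alpha_j$ are units. For sufficiently divisible $n$ we have both $\alpha_j^n\equiv1$ for all $j$ and $c_n\equiv1$. Hence $m\equiv1\pmod\ell$, and so $m=1$.

Thus $c(\sigma)=\alpha_1$ is non-negative and has modulus one. So $c(\sigma)=1$. This proves Theorem \ref{thm: c}, and with it Theorem \ref{thm: main}. \qed

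\end{document}
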